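# The stochastic Landau–Lifshitz–Gilbert equation without regularization: partial regularity in every dimension, non-uniqueness in law, and loss of topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical stochastic Landau–Lifshitz–Gilbert equation on $\mathbb T^n$ with arbitrary spatially smooth noise. For every $n\ge3$ and every finite-energy datum we construct a global solution that is smooth in space outside a closed set of locally finite $n$-dimensional parabolic Hausdorff measure. With noise this is new already for $n=3$. For $n\ge5$ it is new even without noise. For $n=3$ we also prove that no such noise restores uniqueness in law, and that the topology of smooth data can be lost.

## 1. Introduction

Let $n\ge3$, $\lambda>0$ and $E(m)=\frac12\int_{\mathbb T^n}|\nabla m|^2$. We consider
$$dm=-\big(\lambda\, m\times(m\times\Delta m)+m\times\Delta m\big)dt+\sum_k m\times h_k\circ dW^k,\qquad m(0)=m_0\in H^1(\mathbb T^n;\mathbb S^2).\tag{1.1}$$
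The $W^k$ are independent Brownian motions, and $\sum_k\|h_k\|_{C^\ell}^2<\infty$ for every $\ell$. The noise may be zero, finite-dimensional or non-degenerate.

A *martingale solution* consists of a filtered probability space carrying the $W^k$ and an adapted process $m$ such that, almost surely, $|m|=1$,
$$m\in C_tL^2\cap L^\infty_{t,\rm loc}H^1,\qquad m\times\Delta m:=\partial_j(m\times\partial_jm)\in L^2_{t,\rm loc}L^2,$$
and (1.1) holds in $L^2$. It is an *energy solution* if almost surely, for all $t$,
$$E(m(t))+\lambda\int_0^t\|m\times\Delta m\|_2^2\,ds\le E(m_0)+\sum_k\int_0^t\langle\nabla m,m\times\nabla h_k\rangle\circ dW^k.\tag{1.2}$$
The last term means the Itô integral plus
$$\frac12\sum_k\int_0^t\big[\langle\nabla(m\times h_k),m\times\nabla h_k\rangle+\langle\nabla m,(m\times h_k)\times\nabla h_k\rangle\big]ds.$$

### Previous results

Chugreeva and Melcher [CM] wanted to solve (1.1) in the probabilistically strong sense through pathwise uniqueness. They achieved this for $n=2,3$ after adding a second-order term to the energy, and deduced that the regularized flow preserves topology. For (1.1) itself, the best results known to us are as follows.

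*With noise.* Pathwise uniqueness holds for $n=1$ [BGJ2]. For $n=2$ there is a Struwe-type theory [H1, GJM], and the equivariant stochastic harmonic map flow can blow up [H2]. For $n=3$, martingale solutions exist [BGJ1], with no partial regularity theory. Lasarzik, Metzger and Reiter [LMR] recently constructed probabilistically strong solutions of the three-dimensional stochastic harmonic map flow in a relaxed sense, in which only $|m|\le1$ is known.

*Without noise.* Weak solutions exist and need not be unique [AS], and smooth solutions can blow up [DW]. For the harmonic map heat flow, partially regular solutions exist in every dimension [CS]. That proof uses a parabolic monotonicity formula and a Bochner inequality, neither of which is available for (1.1).

For (1.1), there are conditional results for stationary weak solutions [Mo, Li]. Partially regular solutions were constructed by Melcher [M1] for $n=3$ and by Wang [W] for $n\le4$. Their method fails for $n\ge5$, as stressed in [M2, LLW].

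### New results

Let $\mathcal P^n$ denote $n$-dimensional Hausdorff measure for the parabolic metric, in which space-time has dimension $n+2$.

**Theorem A (partial regularity).** *Let $n\ge3$. For every $m_0\in H^1(\mathbb T^n;\mathbb S^2)$ there is a global energy solution with the following property. Almost surely, $m$ and all its spatial derivatives are continuous outside a relatively closed set $\Sigma\subset\mathbb T^n\times(0,\infty)$, and for each $T$*
$$\mathcal P^n(\Sigma\cap\{t\le T\})+\sup_{0<t\le T}\mathcal H^{n-2}(\{x:(x,t)\in\Sigma\})\le\Lambda_T,$$
*where the random variable $\Lambda_T$ has moments of all orders.*

**Theorem B (non-uniqueness in law).** *Let $n=3$. There is a strongly dense set $\mathcal D\subset H^1(\mathbb T^3;\mathbb S^2)$ such that, for every $m_0\in\mathcal D$ and every noise, (1.1) has two global energy solutions whose laws on $C([0,T];L^2)$ are mutually singular for every $T>0$. Pathwise uniqueness fails as well.*

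**Theorem C (loss of topology).** *Let $n=3$. For every noise and all $T,\eta\in(0,1)$, there are a smooth, homotopically nontrivial $m_0$ and a time $t_0<T$ such that:*

1. *with probability at least $1-\eta$, the solution constructed in Theorem A is smooth and null-homotopic at time $t_0$;*
2. *every martingale solution satisfies $\mathbb P(m\in L^\infty(0,T;H^2))\le\eta$.*

Thus pathwise uniqueness, global $H^2$ solvability and conservation of topology all fail in three dimensions once the regularization of [CM] is removed. Theorem B rules out the Yamada–Watanabe route to strong solutions in the energy class. We do not decide whether some probabilistically strong energy solution exists for every datum.

The main new tool is Proposition 2.2. As in [Mo, M1, W], we work on time slices, where the tension is only in $L^2$. This is supercritical for $n\ge5$, so the energy density cannot be controlled at every point. We show instead that the uncontrolled points carry a negligible part of the energy. The covering argument is inspired by Allard's and Brakke's arguments for varifolds (see [Br]).

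## 2. A Caccioppoli inequality with $L^2$ tension

For $\varepsilon>0$ and an $\mathbb R^3$-valued map $u$, set
$$w=\frac{1-|u|^2}{\varepsilon^2},\qquad F=\frac{(1-|u|^2)^2}{4\varepsilon^2},\qquad e=\tfrac12|\nabla u|^2+F,\qquad g=\Delta u+wu.$$
We also allow $\varepsilon=0$, which means $|u|=1$, $w=|\nabla u|^2$ and $F=0$.

In this section $u\in H^2(B_4;\mathbb R^3)$, $|u|\le1$ and $c\in\mathbb S^2$. Constants depend only on $n$ unless indicated. In particular they do not depend on $\varepsilon\ge0$.

The stress tensor $\mathcal T_{jk}(u)=e\,\delta_{jk}-\partial_ju\cdot\partial_ku$ satisfies
$$\partial_j\mathcal T_{jk}=-g\cdot\partial_ku.\tag{2.1}$$
Put $\Theta(x,r)=r^{2-n}\int_{B_r(x)}e$. Multiplying (2.1) by $(y-x)_k$ and integrating over $B_r(x)$ gives, for almost every $r$,
$$\partial_r\Theta=r^{2-n}\int_{\partial B_r}|\partial_ru|^2+2r^{1-n}\int_{B_r}F-r^{1-n}\int_{B_r}g\cdot((y-x)\cdot\nabla u).$$
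By Cauchy–Schwarz it follows that, for $r\le\rho$,
$$\Theta(x,r)^{1/2}\le\Theta(x,\rho)^{1/2}+\int_r^\rho\Big(\tfrac12s^{2-n}\int_{B_s(x)}|g|^2\Big)^{1/2}ds.\tag{2.2}$$

**Lemma 2.1.** *Let $0<\rho\le1$ and $k_\rho(y)=|y|^{1-n}1_{\{|y|<\rho\}}$. Almost everywhere in $B_2$,*
$$e^{1/2}\le C\,k_\rho*(e+|g|)+C\rho^{-n-1}\|u-c\|_{L^1(B_4)}.$$

*Proof.* It suffices to work on $B_{\rho/8}(x_0)$ with $x_0\in B_2$. Take a standard cutoff $\chi$ supported in $B_{\rho/2}(x_0)$ and equal to $1$ on $B_{\rho/4}(x_0)$. Then
$$\Delta(\chi z)=\chi\Delta z+S[z],\qquad S[z]=2\operatorname{div}(z\nabla\chi)-z\Delta\chi.$$
Call a kernel $k$ admissible if $|k(y)|+|y||\nabla k(y)|\le C|y|^{1-n}$. For such a kernel, $|k*S[z]|\le C\rho^{-n-1}\|z\|_{L^1(B_4)}$ on $B_{\rho/8}(x_0)$.

Apply this to $z=u-c$ and the gradient of the Newton kernel. With $I(y)=|y|^{1-n}$ we get
$$|\nabla u|\le C\,I*(\chi|g|+\chi w)+C\rho^{-n-1}\|u-c\|_{L^1}.$$
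If $\varepsilon=0$, then $w=2e$ and we are done.

If $\varepsilon>0$, it remains to bound $I*(\chi w)$ and $F^{1/2}=\varepsilon w/2$. Let $q=1-|u|^2$, so that $0\le q\le2|u-c|$. Direct computation gives
$$w-\tfrac12\Delta q=|\nabla u|^2+4F+u\cdot g=:Z,\qquad|Z|\le4e+|g|.$$
Therefore $\chi w=G_\varepsilon*(\chi Z-\frac12S[q])$, where $G_\varepsilon$ is the kernel of $(1-\frac{\varepsilon^2}2\Delta)^{-1}$.

Both $I*G_\varepsilon$ and $\varepsilon G_\varepsilon$ are admissible, uniformly in $\varepsilon$. Indeed, scaling reduces this to $\varepsilon=1$, and the Bessel kernel $G_1$ has a Newtonian singularity at $0$ and decays exponentially together with its gradient. The two bounds follow. ∎

**Proposition 2.2.** *For every $\eta>0$ there are $\delta,C_\eta>0$ such that $\int_{B_4}e\le\delta$ implies*
$$\int_{B_1}e\le\eta\int_{B_4}(e+|g|^2)+C_\eta\|u-c\|_{L^1(B_4)}^2.$$

*Proof.* Write $\mathcal E=\int_{B_4}e$ and $\mathcal G=\int_{B_4}|g|^2$. We may assume $\mathcal E>0$. Let $\rho\le1/10$, to be chosen, and put $\kappa=\rho^{2-n}\mathcal E$. Let $M$ be the Hardy–Littlewood maximal operator.

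*Step 1: the bad balls carry little energy.* For $x\in B_2$, let $r(x)$ be the largest $r\in(0,\rho]$ with
$$\int_{B_r(x)}|g|^2\ge\kappa\rho^{-1}r^{n-3},$$
and let $r(x)=0$ if there is none. We have $\Theta(x,r)\le\kappa$ for $\rho\le r\le2$. Hence (2.2) gives
$$\Theta(x,r)\le(1+\sqrt2)^2\kappa\le6\kappa\qquad\text{for }r(x)\le r\le2,\ r>0.\tag{2.3}$$

By Vitali's lemma there are disjoint balls $B^i=B_{r_i}(x_i)$, with $r_i=r(x_i)>0$, such that the balls $5B^i$ cover $\{x:r(x)>0\}$. Disjointness and (2.3) give
$$\kappa\sum_ir_i^{n-3}\le\rho\,\mathcal G,\qquad\int_{6B^i}e\le C\kappa r_i^{n-2},\qquad\int_{\bigcup6B^i}e\le C\rho^2\mathcal G.\tag{2.4}$$
Define
$$\psi(x)=\min\Big\{1,\ \operatorname{dist}(x,\mathbb R^n\setminus B_2),\ \inf_i\frac{\operatorname{dist}(x,5B^i)}{r_i}\Big\},\qquad\sigma=\sum_i\kappa r_i^{-2}1_{B^i}.$$
Then $\psi=1$ on $B_1\setminus\bigcup6B^i$. If $\psi(x)>0$, then $r(x)=0$, so (2.3) holds at all scales.

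*Step 2: a weighted maximal estimate.* We claim that if $\psi(x)>0$ and $0<r\le\rho$, then
$$\psi(x)^2r^{-n}\int_{B_r(x)}e\le C\big(M(\psi^2e)(x)+M\sigma(x)+\kappa\big).\tag{2.5}$$
By (2.3), the left side is at most $6\kappa\psi(x)^2/r^2$. This proves the claim when $r\ge\psi(x)/2$.

Suppose $r<\psi(x)/2$. For each $y\in B_r(x)$ with $\psi(y)<\psi(x)/2$, there is an index $i$ with $\operatorname{dist}(y,5B^i)<r_i\psi(x)/2$. Then $y\in6B^i$. Also $r>r_i\psi(x)/2$, because $\operatorname{dist}(x,5B^i)\ge r_i\psi(x)$. Let $\mathcal I$ be the set of indices arising in this way.

If $r_i>r$ for some $i\in\mathcal I$, then $x\in7B^i$. The left side of (2.5) is then at most $24\kappa r_i^{-2}\le CM\sigma(x)$.

Otherwise $B^i\subset B_{8r}(x)$ for all $i\in\mathcal I$, and by (2.4),
$$\psi(x)^2\int_{B_r(x)}e\le4\int_{B_r(x)}\psi^2e+\sum_{i\in\mathcal I}\int_{6B^i}e\le4\int_{B_r(x)}\psi^2e+C\int_{B_{8r}(x)}\sigma.$$
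This proves (2.5).

*Step 3: absorption.* We use Hedberg's argument [He]. If $\int_{B_r(x)}e\le\min(Nr^n,6\kappa r^{n-2})$ for all $r\le\rho$, then
$$k_\rho*e(x)\le C\sum_{r=2^{-j}\rho}\min(Nr,\kappa/r)\le C(\kappa N)^{1/2}.$$
Combining this with Lemma 2.1 and (2.5), we obtain almost everywhere in $B_2$
$$\psi^2e\le C\kappa\big(M(\psi^2e)+M\sigma+\kappa\big)+C(k_\rho*|g|)^2+C\rho^{-2n-2}\|u-c\|_{L^1}^2.\tag{2.6}$$

Let $p=n/(n-1)\in(1,3/2]$. Since $u\in H^2$, we have $\psi^2e\in L^p$. Young's inequality and $\|k_\rho\|_{2n/(2n-1)}=C\rho^{1/2}$ give $\|k_\rho*|g|\|_{L^{2p}(B_2)}^2\le C\rho\mathcal G$. By (2.4),
$$\|\sigma\|_p\le C\|\sigma\|_{3/2}\le C\kappa^{1/3}(\rho\mathcal G)^{2/3}\le C(\kappa+\rho\mathcal G).$$
Take $L^p(B_2)$ norms in (2.6). If $\kappa$ is below a dimensional constant, the maximal theorem lets us absorb the term $M(\psi^2e)$. Adding the last estimate in (2.4) gives
$$\int_{B_1}e\le C\rho^{4-2n}\mathcal E^2+C\rho\,\mathcal G+C\rho^{-2n-2}\|u-c\|_{L^1}^2.$$
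Choose first $\rho$ and then $\delta$ small. ∎

## 3. Small-energy regularity in every dimension

Put $\beta=(1+\lambda^2)^{-1}$, $\alpha=\lambda\beta$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. Constants may now also depend on $\lambda$.

Fix $K>0$. On an open subset of space-time, let $u_i$ be maps with $|u_i|\le1$ and $\partial_tu_i,\nabla^2u_i\in L^2$ that solve
$$\alpha\partial_tu_i+\beta u_i\times\partial_tu_i=\Delta u_i+w_iu_i+f_i,\qquad|f_i|\le K|\nabla u_i|+K^2.\tag{3.1}$$
Here $w_i$, $e_i$ and $g_i$ are formed with parameters $\varepsilon_i\ge0$. Assume that $u_i\to u$ in $L^2$, that $|u|=1$, and that $u\in H^1$ solves
$$\alpha\partial_tu+\beta u\times\partial_tu=\Delta u+|\nabla u|^2u+f,\qquad|f|\le K|\nabla u|+K^2,\tag{3.2}$$
in distributions. Define
$$\Phi(z,r)=\liminf_{i\to\infty}r^{-n}\int_{Q_r(z)}e_i+K^2r^2.$$
This setting is invariant under parabolic rescaling, which replaces $(\varepsilon_i,K)$ by $(\varepsilon_i/r,rK)$.

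**Theorem 3.1.** *There is $\delta_0=\delta_0(n,\lambda)>0$ such that, if $\Phi(z,r)\le\delta_0$, then $u$ and $\nabla u$ are Hölder continuous in $Q_{r/2}(z)$, and $\operatorname{osc}_{Q_{r/2}(z)}u\le C\Phi(z,r)^{1/2}$.*

*Proof.* Take $z=0$ and $r=1$. Write $\Phi(s)=\Phi(0,s)$ and $\Phi=\Phi(1)\le1$. Set
$$O(s)=\inf_{c\in\mathbb R^3}s^{-2}\int_{-s^2}^{s^2}\Big(s^{-n}\int_{B_s}|u-c|\,dx\Big)^2dt.$$
Since $|u|=1$, restricting to $c\in\mathbb S^2$ changes $O(s)$ by a factor of at most $4$.

*Step 1: a parabolic Caccioppoli inequality.* Along a subsequence realizing the lower limit in $\Phi$, we have $\int_{Q_1}e_i\le2\Phi$ and $\int_{Q_1}|f_i|^2\le C\Phi^2$. Test (3.1) with $\zeta^2\partial_tu_i$, where $\zeta$ is a space-time cutoff. The term containing $\beta$ vanishes, and we obtain
$$\sup_{|t|<1/4}\int_{B_{1/2}}e_i+\int_{Q_{1/2}}\big(|\partial_tu_i|^2+|g_i|^2\big)\le C\Phi.\tag{3.3}$$

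If $\Phi$ is small, Proposition 2.2 therefore applies to $B_{1/8}\subset B_{1/2}$ on almost every time slice. Fix its parameter $\eta$ small, integrate in time, and let $i\to\infty$. This gives $\Phi(1/8)\le\Phi/64+K^2/64+CO(1/2)$. By scaling, there is $\delta_1>0$ such that
$$\Phi(8s)\le\delta_1\quad\Longrightarrow\quad\Phi(s)\le\tfrac1{32}\Phi(8s)+CO(4s).\tag{3.4}$$

*Step 2: linear approximation.* Let $c$ be the mean of $u$ over $Q_{1/2}$. By (3.3) and Poincaré's inequality, the $L^2(Q_{1/2})$ norms of $u-c$, $\nabla u$ and $\partial_tu$ are at most $C\Phi^{1/2}$. For $L_c=(\alpha+\beta c\times)\partial_t-\Delta$ we thus have
$$L_cu=|\nabla u|^2u+\beta(c-u)\times\partial_tu+f=:N,\qquad\|N\|_{L^1(Q_{1/2})}\le C\Phi.$$

The matrix $\alpha+\beta c\times$ is normal, with eigenvalues $\alpha$ and $\alpha\pm\mathrm i\beta|c|$. So $L_c$ is a direct sum of complex heat operators. Its fundamental solution $\Gamma$ satisfies $\|\Gamma(t)\|_1+t^{1/2}\|\nabla\Gamma(t)\|_1\le C$. Write $u=c+v+y$ with $y=\Gamma*(N1_{Q_{1/2}})$. Then
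$$L_cv=0\ \text{ in }Q_{1/2},\qquad\sup_t\|y(t)\|_1+\|\nabla y\|_{L^1(Q_{1/2})}\le C\Phi.\tag{3.5}$$
Since $\|v\|_{L^1(Q_{1/2})}\le C\Phi^{1/2}$, interior estimates give $|\nabla v|+|\partial_tv|\le C\Phi^{1/2}$ on $Q_{1/4}$. Hence
$$O(s)\le Cs^2\Phi+Cs^{-2n}\Phi^2\qquad(0<s\le1/2).\tag{3.6}$$
For $s\ge1/4$ this follows directly from the bound on $u-c$.

*Step 3: decay.* If $8^{nk}\Phi\le\delta_1$, we can iterate (3.4) $k$ times and use (3.6):
$$\Phi(8^{-k})\le32^{-k}\Phi+C\sum_{j=1}^k32^{j-k}\big(64^{-j}\Phi+8^{2nj}\Phi^2\big)\le C\,32^{-k}\Phi+C_k\Phi^2.$$
Since $32>8^{3/2}$, we can fix $\theta=8^{-k}$ so that $\Phi(\theta)\le\theta^{3/2}\Phi$ whenever $\Phi$ is small enough. Iterating about each point gives
$$\Phi(z,s)\le Cs^{3/2}\Phi\qquad(z\in Q_{1/2},\ s\le1/2).\tag{3.7}$$
The Poincaré estimate of Step 2 and Campanato's criterion now show that $u$ is parabolically $\frac34$-Hölder, with seminorm at most $C\Phi^{1/2}$.

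*Step 4: the gradient.* Let $\Psi(s)=\int_{Q_s(z)}|\nabla u-(\nabla u)_{Q_s(z)}|$. Use the rescaled decomposition (3.5) on $Q_r(z)$, $r\le1/4$. By (3.7),
$$\int_{Q_r(z)}|\nabla y|\le Cr^{n+1}\Phi(z,2r)\le Cr^{n+5/2}.$$
Interior estimates for $\nabla v$ minus a constant give
$$\Psi(s)\le C(s/r)^{n+3}\Psi(r)+Cr^{n+5/2}\qquad(s\le r).$$
The standard iteration lemma yields $\Psi(s)\le Cs^{n+5/2}$. Thus $\nabla u$ is parabolically $\frac12$-Hölder. ∎

## 4. Construction of solutions

### The rotating frame

We use the Doss–Sussmann transformation, as in [GLT]. Let $H_ky=y\times h_k$ and solve
$$dR=\sum_kH_kR\circ dW^k,\qquad R(0)=\mathrm{Id}.\tag{4.1}$$
This is a linear equation with bounded coefficients in every $H^s$. So $R(x,t)\in SO(3)$, its paths are locally $\frac13$-Hölder with values in every $C^\ell$, and $\sup_{t\le T}\|R(t)\|_{C^\ell}$ has all moments.

With $A_j=R^T\partial_jR$, define the symmetric first-order operator
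$$\mathcal Lu=R^T\Delta(Ru)-\Delta u=2A_j\partial_ju+(\partial_jA_j+A_jA_j)u.$$
On $[0,T]$ we have $|\mathcal Lu|\le K|\nabla u|+K^2|u|$ whenever $K\ge K_T(R):=C_n(1+\sup_{t\le T}\|A(t)\|_{C^1})$.

Let $P:L^2\to[0,\infty)$ be $C^1$, with $P(m_0)=0$ and $P'$ Lipschitz on bounded sets. We need $P\neq0$ only in Section 6. Write $E_\varepsilon=\int e$. We use the Ginzburg–Landau equation
$$\alpha\partial_tu+\beta u\times\partial_tu=\Delta u+wu+\mathcal Lu-P'(u),\qquad u(0)=m_0,\tag{4.2}$$
its consequence
$$u\times(\alpha\partial_tu+\beta u\times\partial_tu)=\partial_j(u\times\partial_ju)+u\times(\mathcal Lu-P'(u)),\tag{4.3}$$
and the energy inequality
$$E_\varepsilon(u(t))+P(u(t))+\alpha\int_0^t\|\partial_su\|_2^2\le E(m_0)+\int_0^t\langle\mathcal Lu,\partial_su\rangle.\tag{4.4}$$
For $\varepsilon\le1$ and $K\ge K_T(R)$, (4.4) and Gronwall's lemma give
$$E_\varepsilon(u(t))+\int_0^t\|\partial_su\|_2^2\le C_{K,T}\,(E(m_0)+t),\qquad t\le T.\tag{4.5}$$

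Suppose $|u|=1$ and $P=0$, and put $m=Ru$. Then (4.3) is equivalent to
$$R\,\partial_tu=-\lambda m\times(m\times\Delta m)-m\times\Delta m,$$
and hence, for adapted $u$, to (1.1) by the product rule. In this case $\alpha|\partial_tu|^2=\lambda|m\times\Delta m|^2$. Testing (4.3) with $u\times\phi$ gives (3.2) with $f=\mathcal Lu-(u\cdot\mathcal Lu)u$.

**Lemma 4.1 (compactness).** *Let $(W_i,R_i,u_i)$ be adapted triples, where $R_i$ solves (4.1) for $W_i$. Suppose the left side of (4.5) is bounded on $[0,T]$ by a fixed increasing function of $T$ and $K_T(R_i)$.*

*Then a subsequence can be realized on one probability space so that it converges almost surely, locally uniformly in time, in $\mathbb R^{\mathbb N}\times C^\infty\times L^2$. In the limit $(W,R,u)$, the process $W$ is Brownian for the joint filtration and $R$ solves (4.1). Moreover, for all $t$,*
$$\int_0^t\langle\mathcal L_iu_i,\partial_su_i\rangle\to\int_0^t\langle\mathcal Lu,\partial_su\rangle.\tag{4.6}$$

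*Proof.* The law of $(W_i,R_i)$ is fixed. Tightness follows from the Rellich and Arzelà–Ascoli theorems, and we apply Skorokhod's theorem. Independence of the increments of $W$ from the past passes to the limit.

Almost surely the $u_i$ are bounded in $L^\infty_tH^1\cap H^1_tL^2$ on bounded time intervals. To prove (4.6), we may therefore replace $A_i$ and $A$ by a single antisymmetric approximation of $A$ in $C_tC^1_x$ that is smooth in time. The resulting error is uniformly small. For smooth coefficients, symmetry gives
$$2\int_0^t\langle\mathcal Lu,\partial_su\rangle=\big[\langle\mathcal Lu,u\rangle\big]_0^t-\int_0^t\langle(\partial_s\mathcal L)u,u\rangle.$$
The right side passes to the limit, since $u_i(s)\to u(s)$ strongly in $L^2$ and weakly in $H^1$ for every $s$. ∎

**Lemma 4.2 (existence).** *For $0<\varepsilon\le1$ there is an adapted weak solution of (4.2), on some stochastic basis, satisfying (4.3) and (4.4). If $P=0$, then $|u|\le1$ and $\nabla^2u\in L^2_{\rm loc}$. As $\varepsilon\to0$, a subsequence converges as in Lemma 4.1 to an $\mathbb S^2$-valued process satisfying (4.3), and (4.4) with $\varepsilon=0$.*

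*Proof.* We follow [AS]. Project (4.2) onto trigonometric polynomials of degree at most $N$, and start from the Fejér mean of $m_0$. The matrix multiplying $\partial_tu$ has symmetric part $\alpha\,\mathrm{Id}$, so this is a locally Lipschitz random ODE. Testing with $\partial_tu$ gives equality in (4.4), with an initial energy that tends to $E(m_0)$. The solutions are thus global and adapted.

Let $N\to\infty$ using Lemma 4.1. The approximations are bounded in $L^\infty_tL^4$, so they converge strongly in $L^3$, and the limit solves (4.2). Lower semicontinuity and (4.6) give (4.4). Test functions in $L^2_t(H^1\cap L^4)$ are allowed, and the choice $u\times\phi$ gives (4.3).

For $P=0$, test with $z=u-\Pi u$, where $\Pi$ is the projection onto the closed unit ball. The map $\Pi$ is $1$-Lipschitz and commutes with rotations, so
$$\langle\Delta u+\mathcal Lu,z\rangle=-\langle\nabla(Ru),\nabla(Ru-\Pi Ru)\rangle\le0.$$
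Also $wu\cdot z\le0$, and $z$ is parallel to $u$. Hence $\frac d{dt}\|z\|_2^2\le0$, which gives $|u|\le1$. Equation (4.2) then shows $\Delta u\in L^2_{\rm loc}$.

Finally apply Lemma 4.1 with $\varepsilon_i\to0$. Since $|u_i|^2\to1$ in $L^2$, the convergence is strong in $L^4$. Thus (4.3) and (4.4) pass to the limit. ∎

**Lemma 4.3 (energy).** *Let $u$ be adapted, with $u(0)=m_0$ and $|u|\le1$, and let it satisfy (4.4). Then $\sup_{t\le T}E_\varepsilon(u(t))+\int_0^T\|\partial_tu\|_2^2$ has all moments, uniformly in $\varepsilon\in[0,1]$. If also $|u|=1$ and (4.3) holds with $P=0$, then $m=Ru$ is an energy solution.*

*Proof.* We have $E_\varepsilon(m)-E_\varepsilon(u)=-\frac12\langle\mathcal Lu,u\rangle$ and $dA_j=\sum_kR^T(\partial_jH_k)R\circ dW^k$. The product rule gives
$$d\big(E_\varepsilon(m)-E_\varepsilon(u)\big)=-\langle\mathcal Lu,\partial_tu\rangle\,dt+\sum_k\langle\nabla m,m\times\nabla h_k\rangle\circ dW^k.$$
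To justify it, mollify $u$ in space. The mollification can be removed because only first derivatives of $u$ occur.

Adding (4.4) and dropping $P\ge0$ gives (1.2), with $E_\varepsilon$ in place of $E$ and with dissipation $\alpha\|\partial_tu\|_2^2$. The Itô correction and the rate of quadratic variation are both at most $C(1+E_\varepsilon(m))$. Stopping, the Burkholder–Davis–Gundy inequality and Gronwall's lemma give the moment bounds for $m$. Finally, $E_\varepsilon(u)\le2E_\varepsilon(m)+\|A\|_2^2$. ∎

## 5. Proofs of Theorems A and C

**Proof of Theorem A.** Take $P=0$ and $u_i\to u$ as in Lemma 4.2. By Lemma 4.3, $m=Ru$ is an energy solution. By the same lemma and Fatou's lemma,
$$\Lambda=\liminf_i\sup_{t\le T+1}E_{\varepsilon_i}(u_i(t))$$
has all moments. Fix a sample point and $K>K_{T+1}(R)$. For large $i$ we are in the setting of Section 3.

Let $\Sigma$ be the complement of the largest open set on which $u$ and $\nabla u$ are locally Hölder continuous. Outside $\Sigma$, (3.2) gives $\nabla^2u\in L^2_{\rm loc}$ and
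$$\partial_tu=(\alpha+\beta u\times)^{-1}\big(\Delta u+|\nabla u|^2u+f\big).$$
This is a strongly parabolic system with Hölder coefficients and data. The coefficients of $\mathcal L$ and all their spatial derivatives are Hölder continuous. Interior Schauder theory and spatial difference quotients therefore show that all spatial derivatives of $u$, and hence of $m$, are continuous outside $\Sigma$.

Let $r<1/2$ satisfy $K^2r^2\le\delta_0/2$. By Theorem 3.1, each $z=(x,t)\in\Sigma$ with $r^2<t\le T$ satisfies
$$\liminf_i\int_{Q_r(z)}e_i\ge\delta_0r^n/2.$$
A disjoint family of such cylinders has at most $C(T+1)\Lambda r^{-n}$ members. If all their centres have the same time coordinate, it has at most $C\Lambda r^{2-n}$ members.

In each case, doubling the radii of a maximal family covers the corresponding part of $\Sigma$. The strip $\{t\le r^2\}$ is covered by $Cr^{-n}$ further cylinders. Letting $r\to0$ proves the theorem with $\Lambda_T=C(T+1)(1+\Lambda)$. ∎

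**Proof of Theorem C.** Choose a deterministic $K$ such that $\Omega_0=\{K_1(R)<K\}$ has probability at least $1-\eta$.

Take a smooth map $\mathbb R^3\to\mathbb S^2$ of Hopf invariant one that equals a constant $c$ outside the unit ball. Rescale it into a ball of radius $r^2$ in $\mathbb T^3$, and call the result $m_0$. By Pontryagin's classification (see [AK]), $m_0$ is not null-homotopic. Moreover $E(m_0)\le Cr^2$ and $\|m_0-c\|_2^2\le Cr^6$.

Put $t_0=2r^2$, where $3r^2<T$. On $\Omega_0$, (4.5) gives
$$\Phi((x,t_0),r)\le C_Kr\quad\text{for all }x,\qquad\|u(t_0)-c\|_2^2\le C_Kr^4.$$
For small $r$, Theorem 3.1 shows that $\Sigma$ misses the time $t_0$. It also shows that $u(t_0)$ has oscillation at most $C_Kr^{1/2}$ on each ball of radius $r/2$. The mean of $u(t_0)$ over such a ball is within $C_Kr^{1/2}$ of $c$.

So $\|u(t_0)-c\|_\infty<1$ for small $r$, and $u(t_0)$ is null-homotopic. So is $m(t_0)$, because $R(t_0)$ is homotopic to $\mathrm{Id}$. This proves (1).

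Now let $m$ be any martingale solution. Consider a sample point of $\Omega_0$ at which $m\in L^\infty(0,T;H^2)$. Then $u=R^Tm\in L^\infty_tH^2\cap H^1_tL^2$. So $u$ is continuous on $\mathbb T^3\times[0,T]$ and satisfies (4.4) with equality and $P=0$.

The constant sequence $u_i=u$, with $\varepsilon_i=0$, is allowed in Section 3. The preceding argument shows that $u(t_0)$ is null-homotopic, which contradicts continuity. This proves (2). ∎

## 6. Proof of Theorem B

Deterministic non-uniqueness [Co, AS] rests on a harmonic map that is a static solution but violates the stress identity. With general noise there is no static solution. We replace it by a solution whose point singularities are pinned by a penalty. In the limit, the force of this penalty disappears from the equation, but its effect on the energy inequality remains. The penalty is modelled on relaxed energies [BBC, BCGS], and Lemma 6.1 on the lower bounds of [BCL].

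### 6.1. The data

Let $\mathcal D$ consist of the maps $m_0\in H^1(\mathbb T^3;\mathbb S^2)$ that are smooth outside a nonempty finite set $\mathcal A$ and, near each $a\in\mathcal A$, have the form
$$m_0(x)=\varphi_a\Big(\frac{x-a}{|x-a|}\Big).\tag{6.1}$$
Here $\varphi_a$ is a conformal diffeomorphism of $\mathbb S^2$, of degree $d_a=\pm1$, that is not an isometry.

Put $\nu_a=d_a\varphi_a^{-1}$, and let $b_a$ be the mean of $\nu_a$ over $\mathbb S^2$. Up to isometries, $\nu_a$ is a nontrivial conformal dilation towards a pole. Hence $0<|b_a|<1$.

The maps (6.1) are harmonic. Therefore $\tau_0=\Delta m_0+|\nabla m_0|^2m_0$ is smooth and vanishes near $\mathcal A$. This identity holds in distributions across $\mathcal A$, because $|\nabla m_0|\le C/|x-a|$.

*The set $\mathcal D$ is dense.* Maps with finitely many singular points are dense in $H^1(\mathbb T^3;\mathbb S^2)$ [BZ, Be]. Let $u$ be such a map, and let $a$ be a singular point, or any point if there is none. Choose a small $s$ for which $s\int_{\partial B_s(a)}|\nabla u|^2$ is small. Replace $u$ in $B_s(a)$ by its homogeneous extension, which has small energy.

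By Hopf's degree theorem, $u(a+s\,\cdot)|_{\mathbb S^2}$ has a finite-energy extension to the unit ball with a nonempty finite singular set, all of type (6.1). Insert a rescaled copy of this extension in $B_{s'}(a)$, at an energy cost $O(s')$. Do this at each singular point and smooth the Lipschitz interfaces. The result lies in $\mathcal D$ and is close to $u$.

Fix $m_0\in\mathcal D$. For a sphere-valued path $u$, define
$$H_u(t)=\sup_{s\le t}\int|\nabla m_0|^2\,|u(s)-m_0|^2.$$
We distinguish two solutions by the behaviour of $H_u(t)/\sqrt t$ as $t\to0$. Below $t\le1$, and constants may depend on $m_0$ and on the sample point.

### 6.2. The Ginzburg–Landau limit moves

Let $u_i\to u$ be as in Theorem A. We claim that almost surely
$$\liminf_{t\to0}H_u(t)/\sqrt t>0.\tag{6.2}$$
Set
$$v_i=u_i-m_0,\qquad Y_i=\int\big(\tfrac12|\nabla v_i|^2+F_i\big),\qquad I_i(t)=\int_0^t\|\partial_su_i\|_2^2.$$
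Integration by parts gives
$$E_{\varepsilon_i}(u_i)=E(m_0)+Y_i+\int\big(|\nabla m_0|^2m_0-\tau_0\big)\cdot v_i.$$
Since $\|v_i(s)\|_2^2\le sI_i(s)$, (4.4) implies
$$Y_i(s)+\alpha I_i(s)\le C\sqrt{sI_i(s)}-\int|\nabla m_0|^2\,m_0\cdot v_i(s).$$
The last term, including its sign, converges uniformly in $s$ to $\frac12\int|\nabla m_0|^2|u(s)-m_0|^2$.

Fix a small $t$. Put $r=\sqrt t$ and $\mu=(t+H_u(t))/r$, and suppose $\mu\le1$. For large $i$ we have $\sup_{s\le t}Y_i(s)+I_i(t)\le C\mu r$. By (4.2) and $\mu\ge r$, there is a time $s<t$ at which $u_i(s)\in H^2$ and $\|g_i(s)\|_2^2\le C\mu/r$.

Fix $a\in\mathcal A$ and let $X=\zeta((x-a)/r)\,b_a$, where $\zeta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Note that $\int_{B_r(a)}|\nabla m_0|^2\le Cr$. At time $s$, (2.1) gives
$$\Big|\int\mathcal T(u_i):\nabla X\Big|\le C\|g_i\|_2\,(r+Y_i)^{1/2}\le C\sqrt\mu.$$
Also
$$\Big|\int\big(\mathcal T(u_i)-\mathcal T(m_0)\big):\nabla X\Big|\le\frac Cr\big(Y_i+\sqrt{rY_i}\big)\le C\sqrt\mu.$$

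On the other hand, $\mathcal T(m_0)$ is divergence-free in the punctured ball, and $\partial_rm_0=0$ there. Moreover $\frac12|\nabla\varphi_a|^2$ is the absolute Jacobian of $\varphi_a$. Hence
$$\Big|\int\mathcal T(m_0):\nabla X\Big|=\Big|b_a\cdot\int_{\mathbb S^2}\tfrac12|\nabla\varphi_a(y)|^2\,y\,dy\Big|=4\pi|b_a|^2.$$
So $\mu$ is bounded below independently of $t$, which proves (6.2).

### 6.3. A calibration

Choose $\xi\in C^\infty(\mathbb T^3)$ with $|\nabla\xi|\le1$ and $\nabla\xi=b_a$ near each $a\in\mathcal A$. Since $|b_a|<1$, it suffices to multiply $b_a\cdot(x-a)$ by a logarithmic cutoff. Define
$$D_j(u)=\tfrac12\epsilon^{jkl}\,u\cdot(\partial_ku\times\partial_lu),\qquad J(u)=\int\nabla\xi\cdot D(u).$$
For $|u|\le1$ we have $|D(u)|\le\frac12|\nabla u|^2$. Thus
$$(E-J)(u)=\int\mathcal Q_{x,u}(\nabla u,\nabla u),$$
where $\mathcal Q_{x,u}$ is a nonnegative symmetric bilinear form, smooth in $(x,u)$. For all matrices $p,p_0$,
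$$\mathcal Q(p,p)\ge2\mathcal Q(p_0,p)-\mathcal Q(p_0,p_0).\tag{6.3}$$
In particular $E-J$ is weakly sequentially lower semicontinuous on $\{u\in H^1:|u|\le1\}$.

**Lemma 6.1.** *For all $u\in H^1(\mathbb T^3;\mathbb S^2)$,*
$$(E-J)(u)\ge(E-J)(m_0)-C(1+\|\nabla u\|_2)\,\|u-m_0\|_2.$$

*Proof.* Let $0\le\zeta_a\le1$ be cutoffs with disjoint supports, equal to $1$ near $a$, and supported where (6.1) holds and $\nabla\xi=b_a$. On the support of $\zeta_a$,
$$\mathcal Q_{x,u}(\nabla u,\nabla u)\ge(\nu_a(u)-b_a)\cdot D(u).$$
Equality holds for $u=m_0$, because $D(m_0)=\frac12|\nabla m_0|^2\nu_a(m_0)$.

Let $\omega$ be the area form of $\mathbb S^2$. Each form $(\nu_a-b_a)_j\,\omega$ has integral zero, so it equals $d\gamma_j$ for a smooth $1$-form $\gamma_j$. We have $u^*d\gamma_j=d(u^*\gamma_j)$, as one sees by extending $\gamma_j$ to $\mathbb R^3$ and mollifying $u$. Therefore
$$\int\zeta_a(\nu_a(u)-b_a)\cdot D(u)\,dx=\int\zeta_a\,dx^j\wedge d(u^*\gamma_j)=\int d\zeta_a\wedge dx^j\wedge u^*\gamma_j.$$

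On the remaining part of the integral, which has weight $1-\sum_a\zeta_a$, use (6.3) with $p_0=\nabla m_0$. Altogether,
$$(E-J)(u)\ge\int\big(V(x,u):\nabla u+V_0(x,u)\big),$$
with equality at $m_0$. The coefficients $V,V_0$ are smooth and vanish for $x$ near $\mathcal A$.

Subtract the value at $m_0$. Integrate $\int V(x,m_0):\nabla(u-m_0)$ by parts, and use the Lipschitz bounds for $V$ and $V_0$ in the other terms. ∎

### 6.4. The pinned solution

Let $\varrho_\eta\ge0$ be a standard even mollifier, and put
$$P_\eta(u)=\Big(\big(J(\varrho_\eta*u)-J(\varrho_\eta*m_0)\big)^2+\eta^2\Big)^{1/2}-\eta.$$
This satisfies the assumptions on $P$ in Section 4. Lemma 4.2 gives sphere-valued processes $u^\eta$ satisfying (4.3) and (4.4) with $P=P_\eta$. By Lemma 4.1, a subsequence converges to some $\tilde u$ as $\eta\to0$.

*The penalty force disappears.* Let $|u|=1$ and $z=\varrho_\eta*u$, and let $\phi$ be smooth. Integration by parts gives
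$$J'(z)[y]=\tfrac32\int\epsilon^{jkl}\partial_j\xi\;y\cdot(\partial_kz\times\partial_lz).$$
We have $\|\varrho_\eta*(u\times\phi)-z\times\phi\|_\infty\le C_\phi\eta$. Lagrange's identity and another integration by parts give
$$J'(z)[z\times\phi]=\tfrac32\int\epsilon^{jkl}\partial_j\xi\,\partial_k(|z|^2)\,\phi\cdot\partial_lz=\tfrac32\int(1-|z|^2)\,\epsilon^{jkl}\partial_j\xi\;\partial_k\phi\cdot\partial_lz.$$
Finally, $\|1-|z|^2\|_2\le2\|u-z\|_2\le C\eta\|\nabla u\|_2$. Consequently
$$|\langle u\times P_\eta'(u),\phi\rangle|\le\big|J'(z)[\varrho_\eta*(u\times\phi)]\big|\le C_\phi\,\eta\,\|\nabla u\|_2^2.$$
So $\tilde u$ solves (4.3) with $P=0$. Since $P_\eta\ge0$, it also satisfies (4.4) with $P=0$. By Lemma 4.3, $\tilde m=R\tilde u$ is an energy solution.

*A second energy inequality survives.* Mollification decreases $E$, so
$$E(u^\eta)+P_\eta(u^\eta)\ge(E-J)(\varrho_\eta*u^\eta)+J(\varrho_\eta*m_0)-\eta.$$
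Insert this in (4.4), and use (4.6) and lower semicontinuity. With $I(t)=\int_0^t\|\partial_s\tilde u\|_2^2$, we obtain
$$(E-J)(\tilde u(t))+\alpha I(t)\le(E-J)(m_0)+C\sqrt{tI(t)}.$$
Lemma 6.1 and $\|\tilde u(t)-m_0\|_2\le\sqrt{tI(t)}$ now give $I(t)\le C\sqrt{tI(t)}$. Hence $I(t)\le Ct$ and $\|\tilde u(t)-m_0\|_2\le Ct$.

Splitting the integral in $H_{\tilde u}$ at distance $s$ from $\mathcal A$ gives $H_{\tilde u}(t)\le C(s+s^{-2}t^2)$. With $s=t^{2/3}$,
$$H_{\tilde u}(t)\le Ct^{2/3}.\tag{6.4}$$

### 6.5. Conclusion

Since $\|R(t)-\mathrm{Id}\|_\infty\le Ct^{1/3}$, replacing $u$ by $Ru$ changes $H_u(t)^{1/2}$ by $O(t^{1/3})=o(t^{1/4})$. By (6.2) and (6.4), almost surely
$$\liminf_{t\to0}\frac{H_m(t)}{\sqrt t}>0,\qquad\lim_{t\to0}\frac{H_{\tilde m}(t)}{\sqrt t}=0.$$
These conditions define disjoint Borel sets of paths on every interval $[0,T]$. The two laws are therefore mutually singular.

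Finally, couple the two solutions so that they are conditionally independent given $W$, as in [YW]. This gives two almost surely different energy solutions on one stochastic basis, with the same noise and the same datum. ∎
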